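\documentclass[12pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cT}{\mathcal{T}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[proposition]{Example}

\begin{document}

\title[Power classes and syzygies]{Power classes and the syzygies of Galois cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $F$ be a field containing a primitive $p$th root of unity. The norm residue theorem gives the generators and relations of the ring $H^*(F,\Fp)$, and the Koszulity conjecture predicts the degrees of its higher syzygies. In this paper we bound these degrees with no further hypothesis on $F$. For $p\geq 7$ and $2j<p$, the $j$th syzygies of $H^*(F,\Fp)$ over the exterior algebra on $F^\times/F^{\times p}$ are generated in degree at most $2j$. It follows that the even part of $H^*(F,\Fp)$ satisfies the Koszul condition through homological degree $(p+1)/2$. We also obtain a vanishing theorem for cohomology with coefficients in modules over elementary abelian Galois groups.
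\end{abstract}

\maketitle

\parskip=6pt plus 2pt minus 2pt

\section{Introduction}

\subsection{Motivation}

When $K=F(\sqrt{a_1},\sqrt{a_2})$ is a biquadratic extension, the Galois module $K^\times/K^{\times 2}$ was decomposed in \cite{CMSS}. The multiplicities of its summands were then found in \cite{CMNSST}. They are governed by linear relations among the classes $(a_1,f)$ and $(a_2,g)$ in $\Br(F)$. In other words, the module structure upstairs records relations in the cohomology ring downstairs.

This principle extends to every elementary abelian extension and to every cohomological degree. As one climbs the socle series of the group ring, one meets first the relations among symbols, then the relations among those relations, and so on. For power classes this is studied in \cite{AGKM,MST}, and the connection with syzygies over an exterior algebra is developed in \cite{Po05}. These computations are pursued because they distinguish absolute Galois groups among profinite groups. One therefore wants to know which restrictions the syzygies satisfy over \emph{every} field.

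The first two steps are supplied by the norm residue theorem of Rost and Voevodsky \cite{Vo}: Galois cohomology is generated in degree $1$, with relations in degree $2$. The expected continuation is the conjecture of Positselski and Vishik \cite{PV,Po05} that Galois cohomology is a Koszul algebra. This is known for local and global fields \cite{Po14} and for pro-$p$ groups of elementary type \cite{MPQT}. By Pstr\k{a}gowski's recent proof of the Elementary Type Conjecture \cite{Ps}, it is therefore known whenever $F^\times/F^{\times p}$ is finite. These results rest on an explicit description of the cohomology ring, which is not available for a field such as $\mathbb{Q}(\zeta_p)(x_1,\dots,x_d)$. We know of no published bound on the higher syzygies that is valid for all fields.

This paper gives such a bound in a range of homological degrees that grows linearly with $p$. The new restriction comes from the homology of the groups $\GL_r(F)$.

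\subsection{Statement of main results}

Throughout, $p$ is an odd prime, and every field is assumed to contain a primitive $p$th root of unity. We use it to identify $\mu_p$ with $\Fp$. For a ring or scheme $R$ over such a field we write $H^n(R)=H^n_{\text{\'et}}(R,\Fp)$. Thus $H^1(F)$ is the space of power classes $J(F)=F^\times/F^{\times p}$. Let $\Lambda$ be the exterior algebra on $J(F)$, so that $H^*(F)$ is a quotient of $\Lambda$. We are interested in the groups
$$T_{j,n}(F)=\Tor^{\Lambda}_{j,n}(H^*(F),\Fp).$$
Here $j$ is the homological degree and $n$ is the internal degree, which we call the \emph{weight}. The norm residue theorem gives $T_{0,n}(F)=0$ for $n>0$ and $T_{1,n}(F)=0$ for $n>2$. Our first result continues this pattern.

\begin{theorem}\label{th:syzygies}
Suppose that $p\geq 7$ and $2j<p$. For every field $F$ containing a primitive $p$th root of unity, we have
$$T_{j,n}(F)=0\qquad\text{for all } n>2j.$$
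\end{theorem}

The bound $n\leq 2j$ is the classical bound for the syzygies of a commutative Koszul algebra (see \cite{ACI}). It fails for general quadratic algebras (Example \ref{ex:symplectic}).

Recall that a connected graded algebra $A$ is Koszul if $\Tor^A_{i,n}(\Fp,\Fp)=0$ for all $n\neq i$. Write $H^{\mathrm{ev}}(F)=\bigoplus_m H^{2m}(F)$, with $H^{2m}(F)$ placed in weight $m$. This ring is generated by the $p$-torsion of $\Br(F)$.

\begin{theorem}\label{th:koszul}
Suppose that $p\geq 7$ and $2\leq i\leq (p+1)/2$. For every field $F$ containing a primitive $p$th root of unity, we have
\begin{itemize}
\item $\Tor^{H^*(F)}_{i,n}(\Fp,\Fp)=0$ for all $n>2i-2$; and
\item $\Tor^{H^{\mathrm{ev}}(F)}_{i,m}(\Fp,\Fp)=0$ for all $m\neq i$.
\end{itemize}
\end{theorem}

Our third result returns to Galois modules. The case of Loewy length $1$ says that every class of positive degree dies over the maximal elementary abelian $p$-extension, which follows from the norm residue theorem.

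\begin{theorem}\label{th:modules}
Suppose that $p\geq 7$. Let $K=F(\sqrt[p]{F^\times})$, and let $M$ be a finite discrete $\Fp[\Gal(K/F)]$-module of Loewy length $\ell\leq (p+1)/2$. Then the restriction map $H^m(F,M)\to H^m(K,M)$ is zero for all $m\geq \ell$.
\end{theorem}

These theorems fall short of the Koszulity conjecture, which asks for the bound $n\leq i$ in place of $n\leq 2i-2$, for all $i$ and all $p$. In particular, they say nothing about square classes. The hypothesis $2j<p$ enters through a factor $(2j)!$ in the Riemann--Roch theorem.

The essential input, besides the norm residue theorem, is the following result of Galatius, Kupers and Randal-Williams. For a commutative ring $R$, block sum makes $\mathbf{B}(R)=\coprod_{r\geq 0}B\GL_r(R)$ an $E_\infty$-space graded by the rank $r$. We write $H^{E_\infty}_{r,d}$ for the homology of its derived indecomposables in rank $r$ and degree $d$.

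\begin{proposition}[\cite{GKRW2}]\label{prop:GKRW}
If $F$ is an infinite field, then $H^{E_\infty}_{r,d}(\mathbf{B}(F);\Z)=0$ for $d<2r-2$. Moreover, $H^{E_\infty}_{2,2}(\mathbf{B}(F);\Z)\simeq\Z/2$ and $H^{E_\infty}_{3,4}(\mathbf{B}(F);\Z)\simeq\Z/3$.
\end{proposition}

The idea that homological stability bounds motivic weights goes back to Suslin \cite{Su84} and Soul\'e \cite{So}. Proposition \ref{prop:GKRW} is related to the homology of the rational Milnor ring in \cite{GKRW2}, and to polylogarithms in \cite{KRS}. Our step is to apply it after dividing out the action of the scalars. This improves the stable range by a factor of $3/2$, and it replaces the cohomology of $F$ by its syzygies.

\subsection{Outline of paper}

We prove Theorem \ref{th:syzygies} by induction on $j$, for all fields at once. The inductive hypothesis is
\begin{equation}\tag{$*_j$}
T_{l,m}(E)=0\text{ for every field $E$, whenever $l<j$ and $m>2l$.}
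\end{equation}
In section \ref{sec:stability} we prove the stability theorem. In section \ref{sec:first.weight} we combine it with Chern classes to treat the single weight $n=2j+1$. In section \ref{sec:higher.weights} we pass from each weight to the next, which completes the proof of Theorem \ref{th:syzygies}. The final section contains the proofs of Theorems \ref{th:koszul} and \ref{th:modules}, together with an example.

\section{Homological stability modulo scalars}\label{sec:stability}

In this section $F$ is infinite, and all colimits are homotopy colimits. Choose a free abelian group $\Gamma$ and a homomorphism $\Gamma\to F^\times$ which induces an isomorphism $\Gamma/p\Gamma\simeq J(F)$. This makes $F$ a $\Z[\Gamma]$-algebra, and $\Z$ is a $\Z[\Gamma]$-algebra via the augmentation. The two-sided bar construction $R_\bullet=B_\bullet(F,\Z[\Gamma],\Z)$ is a simplicial $F$-algebra with
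$$R_k=F[\Gamma^k].$$
Each $R_k$ is a filtered colimit of coordinate rings of split tori. We extend functors on smooth $F$-algebras to such rings by filtered colimits. If $X$ is a functor with values in spaces or spectra, we write
$$LX=|X(R_\bullet)|.$$
Let $\cK$ denote algebraic $K$-theory, regarded as a functor with values in spectra.

A unit of $R$ acts on every free $R$-module by a scalar automorphism, compatibly with direct sums. Hence the group object $B\Gamma$ acts on the graded $E_\infty$-space $\mathbf{B}(F)$. Let
$$\mathbf{V}=\coprod_{r\geq 0}V_r$$
be the orbits of this action, \emph{formed in the category of graded $E_\infty$-spaces}. Explicitly, $\mathbf{V}$ is the realization of the bar construction $[k]\mapsto \mathbf{B}(F)\otimes B\Gamma^k$, where $\otimes$ is the tensor of an $E_\infty$-space with a space. Each $V_r$ is connected, and adding a point $\sigma\in V_1$ gives maps $V_{r-1}\to V_r$.

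The scalar action of $\Gamma^k\subseteq R_k^\times$ extends the map $\mathbf{B}(F)\to\mathbf{B}(R_k)$ to a map $\mathbf{B}(F)\otimes B\Gamma^k\to \mathbf{B}(R_k)$. Since the scalar action is natural in the ring, these form a map of bar constructions. We obtain a rank-preserving map
$$\mathbf{V}\longrightarrow L\mathbf{B}.$$

\begin{lemma}\label{le:completion}
The composite $\mathbf{V}\to L\mathbf{B}\to\Omega^\infty L\cK$ is a group completion. In particular,
$$H_*(\Omega^\infty_0L\cK;\Fp)=\varinjlim_r H_*(V_r;\Fp).$$
\end{lemma}

\begin{proof}
Group completion is a colimit-preserving functor to connective spectra. In simplicial degree $k$ it turns our map into the assembly map $\cK(F)\wedge B\Gamma^k_+\to\cK(F[\Gamma^k])$. This is an equivalence by the fundamental theorem of $K$-theory for regular rings. Taking realizations gives the first assertion, and the group completion theorem gives the second.
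\end{proof}

\begin{proposition}\label{prop:stability}
If $p\geq 7$, then $H_d(V_r,V_{r-1};\Fp)=0$ whenever $2d<3r$.
\end{proposition}

\begin{proof}
We use $\Fp$-coefficients. Call a bidegree $(r,d)$ \emph{steep} if $2d\geq 3r$. We first show that $H^{E_\infty}_{*,*}(\mathbf{V})$ is spanned by $\sigma$ and classes of steep bidegree.

In rank $1$, the $E_\infty$-homology is the homology of $V_1=|BF^\times\times B\Gamma^\bullet|$. The fundamental group of this space is the cokernel of $\Gamma\to F^\times$, which is $p$-divisible. Hence $H_1(V_1)=0$, and every class other than $\sigma$ has $d\geq 2$.

The functors of chains and of derived indecomposables preserve colimits. So the indecomposables of $\mathbf{V}$ in rank $r$ are the $B\Gamma$-orbits of those of $\mathbf{B}(F)$, and are at least as highly connected. By Proposition \ref{prop:GKRW}, a nonzero class has $d\geq 3$ if $r=2$, has $d\geq 5$ if $r=3$, and has $d\geq 2r-2$ if $r\geq 4$. All of these bidegrees are steep.

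By \cite[Sec.~11]{GKRW1}, the $E_\infty$-algebra of chains on $\mathbf{V}$ has a CW model whose cells correspond to a basis of its $E_\infty$-homology. Its skeletal filtration gives a spectral sequence converging to $\bigoplus_r H_*(V_r,V_{r-1})$. The first page is the homology of the cofibre of multiplication by $\sigma$ on the free $E_\infty$-algebra on the cells \cite[Sec.~10]{GKRW1}.

The homology of a free $E_\infty$-algebra is a free graded-commutative algebra. Its generators are the cells and certain iterated Dyer--Lashof operations applied to them \cite[Ch.~I]{CLM}. Each such operation multiplies the rank by $p$ and the degree by at least $p$, so it preserves steepness. A generator obtained from $\sigma$ by one operation has rank $p$ and degree at least $2p-3$. This bidegree is steep because $p\geq 7$. Hence every generator except $\sigma$ is steep, and the first page vanishes when $2d<3r$.
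\end{proof}

\section{Chern classes and the first weight}\label{sec:first.weight}

Let $\cZ_n(X)=R\Gamma(X,\Z(n))[2n]$ be motivic cohomology, regarded as a spectrum. Thus $\pi_i\cZ_n(X)=H^{2n-i}(X,\Z(n))$. Over a perfect field $F$, Friedlander and Suslin \cite{FS} construct a tower of presheaves of spectra on smooth $F$-schemes
$$\cdots\to\cK^{\geq 2}\to\cK^{\geq 1}\to\cK^{\geq 0}=\cK,$$
with cofibre sequences
$$\cK^{\geq n+1}\longrightarrow\cK^{\geq n}\xrightarrow{\ \mathrm{pr}_n\ }\cZ_n,$$
such that $\pi_i\cK^{\geq n}(X)=0$ for $i<n-\dim X$ (see also \cite{Le}).

On a split torus, $H^a(-,\Z(n))$ vanishes for $a>n$. Hence $\cZ_n(R_k)$ and $\cK^{\geq n}(R_k)$ have no homotopy below degree $n$, and the same holds for $L\cZ_n$ and $L\cK^{\geq n}$. In particular, $L$ commutes with $\Omega^\infty$ on these functors.

The presheaf $\Omega^\infty\cK$ is the motivic localization of $\Z\times B\GL$ \cite[Sec.~4.3]{MV}. The $n$th Chern class is therefore a pointed map of presheaves of spaces
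$$c_n:\Omega^\infty\cK\to\Omega^\infty\cZ_n,$$
which is unchanged by adding a trivial bundle. We need two familiar properties of it, stated at the level of presheaves so that we may apply $L$.

\begin{lemma}\label{le:chern}
Let $n\geq 1$. As maps of presheaves, the restriction of $c_n$ to $B\GL_{n-1}$ is nullhomotopic, and its restriction to $\Omega^\infty\cK^{\geq n}$ is homotopic to $(-1)^{n-1}(n-1)!\,\mathrm{pr}_n$.
\end{lemma}

\begin{proof}
Homotopy classes of maps $B\GL_{n-1}\to\Omega^\infty\cZ_n$ form the Chow group $CH^n(B\GL_{n-1})$. The $n$th Chern class of the universal bundle of rank $n-1$ is zero, which gives the first assertion.

For the second we recall the construction in \cite{FS}. One starts from the presheaf which sends $X$ to the $K$-theory of $Y=X\times\mathbb{A}^n$ with supports in closed subsets $Z$ that are quasi-finite over $X$. Applying the singular construction and Zariski sheafification gives $\cK^{\geq n}$. The map to $\cK$ forgets supports, and $\mathrm{pr}_n$ sends a class to its codimension $n$ cycle.

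Both maps in the statement thus arise from natural maps
$$\Omega^\infty\cK(Y\text{ on }Z)\longrightarrow\Omega^\infty\cZ_n(Y\text{ on }Z).$$
Since $Z$ has codimension at least $n$, the target is discrete: it is the group of codimension $n$ cycles supported on $Z$. So it suffices to compare the two maps on $\pi_0$, and we may do so at the generic points of $Z$. There the assertion is the Riemann--Roch formula $c_n(\mathcal{O}_Z)=(-1)^{n-1}(n-1)!\,[Z]$ (see \cite[Ex.~15.3.1]{Fu}).
\end{proof}

The next result shows how the syzygies enter.

\begin{lemma}\label{le:bar}
The spectrum $L\cZ_m/p$ has a finite filtration with quotients $Y_0,\dots,Y_m$ such that
$$\pi_iY_r\simeq T_{i-m-r,\,m-r}(F).$$
\end{lemma}

\begin{proof}
Our root of unity gives a class $\tau\in H^0(F,\Z/p(1))$. By the norm residue theorem in its Beilinson--Lichtenbaum form \cite{SV,Vo}, the mod $p$ motivic cohomology ring of $F$ is $H^*(F)[\tau]$. Since $p$ is odd, the mod $p$ motivic cohomology ring of $R_k$ is then $H^*(F)[\tau]\otimes\Lambda^{\otimes k}$.

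It follows that the cofibre of $\tau:\Sigma^2\cZ_{m-1}(R_k)/p\to\cZ_m(R_k)/p$ has homotopy only in degree $m$, where it is the weight $m$ part of $H^*(F)\otimes\Lambda^{\otimes k}$. As $k$ varies, these groups form the weight $m$ part of the bar construction $B_\bullet(H^*(F),\Lambda,\Fp)$. So the cofibre $Y_0$ of $\Sigma^2L\cZ_{m-1}/p\to L\cZ_m/p$ has $\pi_iY_0=T_{i-m,m}(F)$. The result follows by induction on $m$.
\end{proof}

\begin{proposition}\label{prop:first.weight}
Suppose that $p\geq 7$, that $2\leq 2j<p$, and that $(*_j)$ holds. Then $T_{j,2j+1}(F)=0$ for every field $F$.
\end{proposition}

\begin{proof}
If $F$ is finite, then $H^*(F)=\Lambda$ and there is nothing to prove. Passing to the perfect closure does not change $H^*(F)$. So we may assume that $F$ is infinite and perfect. Put
$$n=2j+1,\qquad i=n+j=3j+1,\qquad T=T_{j,n}(F).$$

We first locate $T$ in $L\cZ_n/p$. By Lemma \ref{le:bar}, the groups which contribute to the homotopy of this spectrum in degrees at most $i$ are the $T_{l,n-r}(F)$ with $l\leq j-r$. These satisfy $n-r>2l$. By $(*_j)$ they all vanish, except for $T$ itself. So $L\cZ_n/p$ has no homotopy below degree $i$, and $\pi_i(L\cZ_n/p)=T$. Truncation of complexes of $\Fp$-vector spaces gives a map $L\cZ_n\to L\cZ_n/p\to T[i]$, and hence a map
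$$\kappa:\Omega^\infty L\cZ_n\to K(T,i)$$
to an Eilenberg--Mac Lane space. It induces an isomorphism on the mod $p$ homotopy groups $\pi_i(-;\Z/p)$, both of which are $T$.

Next we claim that $\mathrm{pr}_n:\pi_i(L\cK^{\geq n}/p)\to\pi_i(L\cZ_n/p)$ is surjective. It suffices to show that $\pi_{i-1}(L\cK^{\geq n+1}/p)=0$. Since $L\cK^{\geq m}$ has no homotopy below degree $m$, this follows if $\pi_{i-1}(L\cZ_m/p)=0$ for all $m>n$. The groups which contribute here are the $T_{l,m-r}(F)$ with $l=i-1-m-r$. They have $l\leq j-2-r$ and $m-r\geq 2j+2-r>2l$, so they vanish by $(*_j)$.

Now consider the composite
$$\phi:\Omega^\infty_0L\cK\xrightarrow{\ c_n\ }\Omega^\infty L\cZ_n\xrightarrow{\ \kappa\ }K(T,i).$$
The integer $(n-1)!=(2j)!$ is prime to $p$. By the claim and Lemma \ref{le:chern}, the map $\phi$ therefore induces a surjection
$$\pi_i(\Omega^\infty_0L\cK;\Z/p)\twoheadrightarrow T.$$

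On the other hand, we have $2i=6j+2<3n$. By Proposition \ref{prop:stability}, the group $H_i(V_r,V_{r-1};\Fp)$ vanishes for every $r\geq n$. So Lemma \ref{le:completion} shows that $V_{n-1}\to\Omega^\infty_0L\cK$ is surjective on $H_i(-;\Fp)$, and hence injective on $H^i(-;T)$. This map factors through $LB\GL_{n-1}$, on which $c_n$ is nullhomotopic by Lemma \ref{le:chern}. Thus $\phi$ is nullhomotopic, and $T=0$.
\end{proof}

\section{Passing to higher weights}\label{sec:higher.weights}

Chern classes give no information once $n>p$. To reach all weights we use the filtration of $F(t)$ by degree, as in \cite{Mi,BT}, together with the semilocal simplices used in \cite{SV,Su03}. In this section $p$ may be any odd prime.

For a ring or scheme $R$, let $D^l(H^1(R))$ be the $l$th divided power of $H^1(R)$. The Koszul complex $C_n(R)$ has
$$H^{n-l}(R)\otimes D^l(H^1(R))$$
in homological degree $l$. Its differential is the comultiplication $D^l\to H^1\otimes D^{l-1}$ followed by the cup product. We write $T_{l,n}(R)$ for its homology; for a field this agrees with our earlier notation. The complex depends functorially on the graded ring $H^*(R)$, and it commutes with filtered colimits.

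For the rest of this section we assume that
\begin{equation}\label{eq:assumption}
(*_j)\text{ holds},\qquad n\geq 2j+2,\qquad T_{j,n-1}(E)=0\text{ for every field }E.
\end{equation}
We abbreviate $\cT=T_{j,n}$. Our goal is to show that $\cT$ vanishes on fields.

Let $Q$ be a discretely valued field with uniformizer $\pi$ and residue field $E$ of the same characteristic. There is a specialization homomorphism of graded rings $s_\pi:H^*(Q)\to H^*(E)$, which sends $(u\pi^e)$ to $(\overline{u})$ for every unit $u$. On classes coming from the valuation ring, it is restriction to the closed point. It induces a map $\cT(Q)\to\cT(E)$.

\begin{lemma}\label{le:homotopy}
For every field $F$, the map $\cT(F)\to\cT(F(t))$ is an isomorphism.
\end{lemma}

\begin{proof}
The map $s_t$ is a retraction, so only surjectivity is at issue. Well-order the monic irreducible polynomials so that their degrees are nondecreasing. Let $S$ range over the rings obtained from $F[t]$ by inverting an initial segment. We will prove the following statement by induction on $l$:
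\begin{equation}\label{eq:onto}
T_{l,m}(F)\to T_{l,m}(S)\text{ is onto if $l<j$ and $m\geq 2l+2$, or if }(l,m)=(j,n).
\end{equation}
When $l<j$, this says that $T_{l,m}(S)=0$. We have $H^*(F[t])=H^*(F)$, and limit stages are filtered colimits. So it suffices to consider one step $S'=S[1/P]$ and to show that $H_l(C_m(S')/C_m(S))=0$.

Put $E=F[t]/(P)$. Every nonzero element of $E$ is represented by a polynomial of degree less than $\deg P$, and such a polynomial is a unit of $S$. Since $H^*(E)$ is generated in degree $1$, the map $H^*(S)\to H^*(E)$ is surjective. The Gysin sequence therefore breaks into short exact sequences
$$0\to H^a(S)\to H^a(S')\to H^{a-1}(E)\to 0.$$
In particular $H^1(S')=H^1(S)\oplus\Fp\cdot(P)$.

Write $D=D^*(H^1(S))$, and write $\gamma_w$ for the $w$th divided power of $(P)$. Filter the Koszul complex of $S'$ by the subcomplexes
$$\mathcal{F}_w=\big(H^*(S)\otimes D\gamma_w\big)\oplus\bigoplus_{u<w}\big(H^*(S')\otimes D\gamma_u\big).$$
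Then $\mathcal{F}_0$ is the Koszul complex of $S$. For $w\geq 1$, the weight $m$ part of $\mathcal{F}_w/\mathcal{F}_{w-1}$ is an extension of $C_{m-w}(S)[w]$ by the weight $m-w$ part of $(H^*(E)\otimes D)[w-1]$.

Let $W$ be the kernel of $H^1(S)\twoheadrightarrow H^1(E)$. After we choose a splitting, $H^*(E)\otimes D$ becomes the tensor product of the Koszul complex of $E$ with $D^*(W)$, where the latter has zero differential. So the groups which contribute to $H_l(C_m(S')/C_m(S))$ are sums of copies of
$$T_{l-w,\,m-w}(S)\quad(w\geq 1)\qquad\text{and}\qquad T_{l-v+1,\,m-v}(E)\quad(v\geq 1).$$
The groups of the first kind vanish by induction on $l$, because $m-w\geq 2(l-w)+2$. Those of the second kind satisfy $m-v>2(l-v+1)$. They vanish by $(*_j)$, except for $T_{j,n-1}(E)$, which vanishes by \eqref{eq:assumption}. This proves \eqref{eq:onto}.
\end{proof}

Specializations along two transverse divisors need not commute on cohomology. They do commute on $\cT$.

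\begin{lemma}\label{le:commute}
Let $\mathcal{O}$ be a two-dimensional regular local ring over $F$, with parameters $x,y$, fraction field $Q$, and residue field $E$. Then $s_ys_x=s_xs_y$ as maps $\cT(Q)\to\cT(E)$.
\end{lemma}

\begin{proof}
Since $H^*(Q)$ is generated in degree $1$, a cycle $\xi\in C_n(Q)$ can be written in terms of finitely many elements $f_1,\dots,f_e\in Q^\times$. Repeatedly blow up the nodes of the total transform of the curve $xy=0$. After finitely many steps we can arrange that each $f_a$ is, at every node, a unit times a Laurent monomial in $x$ and $y$. (Take a regular subdivision of the normal fans of the Newton polygons of their numerators and denominators.)

The total transform is now a chain of curves joining the strict transform of $x=0$ to that of $y=0$. Each interior curve is a projective line over $E$ with a monomial coordinate $w$, and its nodes are at $w=0$ and $w=\infty$.

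For a curve $C$ in the chain and a node $z\in C$, let $s_{C,z}:H^*(Q)\to H^*(E)$ be specialization along $C$ and then at $z$, using monomials as uniformizers. This ring homomorphism kills $(x)$ and $(y)$, and it sends a unit of the composite valuation to its residue. So it does not depend on which monomials are used. At the two ends of the chain we recover $s_ys_x$ and $s_xs_y$.

If $C$ and $C'$ meet at $z$, then $s_{C,z}$ and $s_{C',z}$ agree on every $f_a$, and hence on $\xi$. If $z$ and $z'$ are the two nodes of an interior curve $C$, then $s_{C,z}$ and $s_{C,z'}$ consist of the same map $\cT(Q)\to\cT(E(w))$, followed by two retractions of $\cT(E)\to\cT(E(w))$. These retractions coincide by Lemma \ref{le:homotopy}. Moving along the chain gives the result.
\end{proof}

Let $X_k$ be the semilocalization at its vertices of the simplex
$$\Delta^k=\operatorname{Spec}F[t_0,\dots,t_k]/(t_0+\dots+t_k-1).$$
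For $m\geq 1$, the total complex of $\Z(m)(X_\bullet)$ is acyclic \cite[Sec.~2]{Su03}. This is the vanishing of the zero slice of $\Z(m)$ (see also \cite{Le}). Since $X_k$ is smooth and semilocal, the norm residue theorem identifies the cone of $\tau:\Z/p(m-1)(X_k)\to\Z/p(m)(X_k)$ with $H^m(X_k)[-m]$. Therefore
\begin{equation}\label{eq:acyclic}
\text{the complex $H^m(X_\bullet)$ is acyclic for every $m\geq 2$.}
\end{equation}

\begin{proposition}\label{prop:next.weight}
Under the assumptions \eqref{eq:assumption}, we have $T_{j,n}(F)=0$ for every field $F$.
\end{proposition}

\begin{proof}
As before, we may assume that $F$ is infinite and perfect. Consider the site whose objects are \'etale maps $U\to X_k$ for $k\geq 0$, whose morphisms are the maps lying over iterated face inclusions, and whose topology is the Nisnevich topology. The complexes $C_n(U)$ form a complex of presheaves on this site. A henselian local ring has the same cohomology as its residue field. So by $(*_j)$, the homology sheaves of $C_n$ vanish in degrees less than $j$.

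Define
$$\widetilde{\cT}(U)=\prod_{\eta}\cT(F(\eta)),$$
where $\eta$ runs over the generic points of $U$. We restrict along \'etale maps by functoriality, and to the face $t_a=0$ by $s_{t_a}$. These two operations commute, and Lemma \ref{le:commute} gives the identities between faces. So $\widetilde{\cT}$ is a presheaf. On each $X_k$ it is the direct image of a Nisnevich sheaf on the generic point. Hence it is a sheaf with no higher cohomology.

Restriction to generic points is a map of presheaves $H_j(C_n)\to\widetilde{\cT}$. Since the lower homology sheaves vanish, this map determines a morphism $C_n\to\widetilde{\cT}[j]$ in the derived category of sheaves. Since $\widetilde{\cT}$ has no higher cohomology, we obtain such a morphism in the derived category of presheaves as well.

Evaluate this morphism on $X_\bullet$ and pass to total complexes. By Lemma \ref{le:homotopy}, the semi-simplicial group $\widetilde{\cT}(X_\bullet)$ is constant with value $\cT(F)$. We get morphisms
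$$C_n(F)\longrightarrow\operatorname{Tot}C_n(X_\bullet)\longrightarrow\cT(F)[j]$$
whose composite is the identity on $H_j$.

It remains to see that the first arrow is zero on $H_j$. Let $C'(U)$ be the complex with $H^{n-l}(U)\otimes D^l(J(F))$ in degrees $0\leq l\leq j$, and with the Koszul differential. It maps naturally to $C_n(U)$, and every $j$-cycle of $C_n(F)$ is a cycle of $C'(F)$. But $n-l\geq 2$ for $l\leq j$, so $\operatorname{Tot}C'(X_\bullet)$ is acyclic by \eqref{eq:acyclic}. Hence $\cT(F)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:syzygies}]
The case $j=0$ is the surjectivity of $\Lambda\to H^*(F)$. Suppose that $2\leq 2j<p$ and that $(*_j)$ holds. Proposition \ref{prop:first.weight} shows that $T_{j,2j+1}$ vanishes on all fields. Applying Proposition \ref{prop:next.weight} repeatedly gives the same for $T_{j,n}$ whenever $n\geq 2j+2$.
\end{proof}

\section{Some consequences}\label{sec:consequences}

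We now deduce the other two theorems. That a linear bound on syzygies makes Veronese subrings Koszul is due to Backelin \cite{Ba}. We include an argument because we need a version in a bounded range of homological degrees.

\begin{proof}[Proof of Theorem \ref{th:koszul}]
Write $A=H^*(F)$ and $\Tor_a=\Tor^A_a(\Fp,\Fp)$. The change of rings spectral sequence for $\Lambda\twoheadrightarrow A$ reads
$$E^2_{a,b}=\Tor_a\otimes T_{b,*}(F)\ \Longrightarrow\ \Tor^\Lambda_{a+b}(\Fp,\Fp),$$
and its abutment in degree $i$ is concentrated in weight $i$. We use induction on $i$. The groups $\Tor_0$ and $\Tor_1$ have weights $0$ and $1$, so we may assume that $\Tor_a$ has weights at most $2a$ for all $a<i$.

A nonzero element of $E^2_{i,0}$ of weight $n>2i-2\geq i$ cannot survive. It must support a differential into $E^r_{i-r,r-1}$ for some $2\leq r\leq i$. Since $2(r-1)<p$, Theorem \ref{th:syzygies} shows that this group has weights at most $2(i-r)+2(r-1)=2i-2$. This proves the first assertion.

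For the second, let $B(n)$ be the weight $n$ part of the reduced bar complex of $A$. Its summands are indexed by sets of cut points in $\{1,\dots,n-1\}$, and its differential erases a cut. The weight $m$ bar complex $B^{\mathrm{ev}}(m)$ of $H^{\mathrm{ev}}(F)$ is the subcomplex of $B(2m)$ with no odd cuts.

Given a set $S$ of $k$ odd cuts, the summands containing $S$ form a quotient complex $B_S=B(n_0)\otimes\dots\otimes B(n_k)$. Here $n_0+\dots+n_k=2m$, and $n_1,\dots,n_{k-1}$ are even. Inclusion--exclusion gives an exact sequence of complexes
$$0\to B^{\mathrm{ev}}(m)\to B(2m)\to\bigoplus_{|S|=1}B_S\to\bigoplus_{|S|=2}B_S\to\cdots.$$

Suppose that $H_i(B^{\mathrm{ev}}(m))\neq 0$. Then $i\leq m$, and $H_{i+k}(B_S)\neq 0$ for some $S$ with $|S|=k$. So $i+k=i_0+\dots+i_k$, where each $H_{i_a}(B(n_a))$ is nonzero. Each $i_a$ is at least $1$, and hence each is at most $i$. The first assertion gives $n_a\leq 2i_a-1$, and so $n_a\leq 2i_a-2$ when $n_a$ is even. If $k=0$ this yields $m<i$, which is impossible. If $k\geq 1$ it yields
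$$2m\leq 2(i+k)-2-2(k-1)=2i,$$
and so $m=i$.
\end{proof}

The next proof uses the socle filtration of the regular representation, as in \cite{Po05}.

\begin{proof}[Proof of Theorem \ref{th:modules}]
Let $G=\Gal(K/F)$, so that $\operatorname{Hom}(G,\Fp)=J(F)$. Let $P$ be the module of locally constant functions $G\to\Fp$. Let $P_s$ be the submodule killed by the $(s+1)$st power of the augmentation ideal; it consists of the polynomials of degree at most $s$ in the characters of $G$. For $s<p$ we have
$$P_s/P_{s-1}\simeq\operatorname{Sym}^s(J(F))\simeq D^s(J(F)).$$
The connecting homomorphisms between the cohomology groups of consecutive quotients are, up to sign, the Koszul differentials.

We claim that $H^m(F,P_s)\to H^m(F,P)$ is zero for $s\leq\ell-1$. We use induction on $s$, starting from $P_{-1}=0$. The image of a class $x\in H^m(F,P_s)$ in $H^m(F)\otimes D^s(J(F))$ is a Koszul cycle. Since $m+s>2s$ and $2s<p$, Theorem \ref{th:syzygies} shows that it is a boundary. So we may change $x$ by an element in the image of $H^{m-1}(F,P_{s+1}/P_s)$ so that it comes from $H^m(F,P_{s-1})$. This does not affect its image in $H^m(F,P)$, and the claim follows.

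Every linear form $\lambda:M\to\Fp$ defines a module map $M\to P$, whose image lies in $P_{\ell-1}$. Under Shapiro's isomorphism $H^m(F,P)\simeq H^m(K)$, the induced map on cohomology is restriction to $K$ followed by $\lambda$. By the claim, this composite is zero for every $\lambda$. Since $H^m(K,M)=H^m(K)\otimes M$, restriction itself is zero.
\end{proof}

We close with a quadratic algebra that is excluded by Theorem \ref{th:syzygies}.

\begin{example}\label{ex:symplectic}
Let $p\geq 7$. Let $\Lambda_0$ be the exterior algebra on $x_1,y_1,x_2,y_2,x_3,y_3$, and put
$$\omega=x_1y_1+x_2y_2+x_3y_3,\qquad A=\Lambda_0/(\omega).$$
This is the algebra defined by a single relation of the shape $(a_1,b_1)+(a_2,b_2)+(a_3,b_3)=0$ among cyclic algebras.

Multiplication by $\omega$ is injective on $\Lambda_0$ in degrees at most $2$, while $x_1x_2x_3\,\omega=0$. So the annihilator of $\omega$ has a minimal generator in degree $3$, and $\Tor^{\Lambda_0}_{2,5}(A,\Fp)\neq 0$. On the other hand, Theorem \ref{th:syzygies} gives $T_{2,5}(F)=0$ for every field $F$. Since the Koszul complex is functorial in the graded ring, $A$ is not a retract of $H^*(F)$ for any field $F$ containing a primitive $p$th root of unity, whether $J(F)$ is finite or infinite.
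\end{example}

\end{document}
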